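\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\O{{\mathcal O}}
\def\lct{{\rm lct}}
\def\ord{{\rm ord}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{preremark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[]{The complex Brunn-Minkowski inequality, linear systems on abelian varieties and coverings of abelian groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an ample line bundle $L$ on a complex abelian variety is base point free if $L^k\cdot B>k^k$ for every abelian subvariety $B$ of dimension $k>0$, and has property $N_p$ if $L^k\cdot B>((p+2)k)^k$. This is the conjecture of Ito and Lozovanu. The main step uses Berndtsson's convexity theorem to show that the stability threshold of $L$ is computed by a valuation centered on an abelian subvariety. As an application we show that if $k$ cosets cover an abelian group irredundantly, then the intersection of the corresponding subgroups has index at most $k^k/k!$. This gives the exponential bound conjectured by Pyber and Szegedy, and the Alon-Jaeger-Tarsi conjecture for all fields with at least 8 elements.
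\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex abelian variety of dimension $n$, let $M$ be an ample line bundle on $X$ and let $\Gamma$ be a finite subgroup of $X$. We say that $M$ {\it separates} $\Gamma$ if the restriction map
$$
H^0(X,M)\to H^0(\Gamma, M|_\Gamma)
$$
is surjective. When $\Gamma=\{0\}$ this means that the origin is not a base point of $M$.

Each abelian subvariety $B$ gives a necessary condition. If $B$ has dimension $k$, the space of sections of $M$ over $B$ has dimension $M^k\cdot B/k!$, so we must have
$$
M^k\cdot B\geq k!\,|\Gamma\cap B|.
$$
Our main result says that these conditions become sufficient when $k!$ is replaced by $k^k$.

\begin{thm} Assume that
\be
M^k\cdot B> k^k\,|\Gamma\cap B|
\ee
for every abelian subvariety $B\subseteq X$ of dimension $k\geq 1$. Then $M$ separates $\Gamma$.
\end{thm}

The case of the subgroups $X[b]$ of $b$-torsion points governs the equations of $X$. Jiang and Pareschi, \cite{JP}, define the {\it basepoint-freeness threshold} $\beta(L)$ of an ample line bundle $L$ as the infimum of the rational numbers $a/b$ such that a general line bundle numerically equivalent to $abL$ separates $X[b]$. They prove that $L$ is projectively normal if $\beta(L)<1/2$. Caucci, \cite{Caucci}, proves that $L$ has property $N_p$ if $\beta(L)<1/(p+2)$. Recall that $N_0$ is projective normality, that $N_1$ adds that the ideal of $X$ is generated by quadrics, and that $N_p$ adds that the first $p-1$ modules of syzygies among these quadrics have linear generators.

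\begin{thm} Let $L$ be an ample line bundle on $X$. Then
\be
\beta(L)\leq \max_B\frac{k}{(L^k\cdot B)^{1/k}},
\ee
where $B$ runs over the abelian subvarieties of dimension $k\geq 1$. If $L^k\cdot B>k^k$ for all such $B$, then $L$ is base point free. If $p\geq 0$ and $L^k\cdot B>((p+2)k)^k$ for all such $B$, then $L$ has property $N_p$.
\end{thm}

This was conjectured by Ito, \cite{Ito1}, and Lozovanu, \cite{Lozovanu}, as a counterpart of Fujita's conjecture for polarizations that are not multiples of other ones. Multiples are covered by Pareschi's theorem, \cite{Pareschi}, that $(p+3)L$ has property $N_p$. For general $L$, Lazarsfeld, Pareschi and Popa, \cite{LPP}, showed that $N_p$ follows from the existence of a divisor with a suitable isolated singularity. Building on this, the conjecture was proved for surfaces in \cite{Ito1}, after work of K\"uronya and Lozovanu, \cite{KL}, and for threefolds in \cite{Ito2}, after \cite{Lozovanu}. In arbitrary dimension the best result known to me is that of Jiang, \cite{Jiang}, who needs the bound $(2(p+2)n)^k$ in place of $((p+2)k)^k$.

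Since $k^k<e^kk!$, Theorem 1.2 and the necessary conditions above determine $\beta(L)$ up to a factor that is independent of the dimension:
\be
\max_B\, h^0(B,L)^{-1/k}\leq\beta(L)\leq e\,\max_B\, h^0(B,L)^{-1/k}.
\ee
We shall see in section 7 that $e$ cannot be replaced by a number smaller than 2.

It is easy to find a divisor which is singular enough at the origin. The difficulty is that it may be just as singular along some subvariety about which (1.1) says nothing. Earlier proofs cut this subvariety down step by step, and lose in the constants. We will instead choose the singularity by a variational principle and show that it then sits on a subgroup.

The model for the argument is Berndtsson's proof of the Bando-Mabuchi theorem, \cite{B2}. His complex Brunn-Minkowski inequality says that $-\log\int e^{-\phi_t}$ is convex along subgeodesics. Hence the Ding functional is constant on the geodesic between two of its minimizers, and he concludes that they differ by the flow of a holomorphic vector field. Our functional is $A(v)-\delta S(v)$, where $v$ is a valuation, $A(v)$ is its log discrepancy and $S(v)$ is the mean order of vanishing of sections along $v$. One may think of it as the slope at infinity of a Ding functional. The Brunn-Minkowski inequality, in its local form from \cite{B1}, produces a minimizer between any two minimizers whose centers meet. On an abelian variety the vector fields are given in advance, and every translate of a minimizer is a minimizer. Comparing a minimizer with its own translates we find that a minimal center is a translate of an abelian subvariety.

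This is carried out in sections 3 and 4. By itself it would give Theorem 1.1 with $(k+1)^k$ in place of $k^k$. The missing factor is gained in section 5, and the proofs of Theorems 1.1 and 1.2 are completed in section 6.

In section 7 we apply Theorem 1.1 to varieties isogenous to products of elliptic curves, where it becomes a statement about finite groups. A covering of a group by cosets is {\it irredundant} if none of the cosets can be omitted.

\begin{thm} Let $x_1+H_1,\ldots,x_k+H_k$ be an irredundant covering of an abelian group $G$. Then
$$
[G:H_1\cap\ldots\cap H_k]\leq k^k/k!\,<e^k.
$$
\end{thm}

For arbitrary groups Neumann, \cite{Neumann}, proved that the index is bounded in terms of $k$, and the optimal bound is $k!$. That an exponential bound holds for abelian groups was conjectured by Pyber, \cite{Pyber}, for coverings by subgroups and by Szegedy, \cite{Szegedy}, for cosets. The best earlier bound that I know of is $e^{O(k\log\log k)}$, due to Nagy, Pach and Tomon, \cite{NPT}.

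\begin{cor} Let $q\geq 8$ be a prime power and let $T$ be an invertible matrix over $\F_q$. Then there is a vector $x$ such that neither $x$ nor $Tx$ has a zero coordinate.
\end{cor}

The Alon-Jaeger-Tarsi conjecture is the same statement for $q\geq 4$. It was proved by Alon and Tarsi, \cite{AT}, when $q$ is not a prime, and by Nagy and Pach, \cite{NP}, for primes $q>61$, $q\neq 79$. Our method does not reach the two remaining cases $q=5$ and $q=7$.

Several ideas below come from elsewhere. The sum of valuations in section 3 is essentially due to Xu and Zhuang, \cite{XZ}, who obtained it from multiplier ideals and used it to prove uniqueness of minimizers of the normalized volume. We give a direct proof from Berndtsson's theorem. Section 5 extends an inequality of K. Fujita, \cite{Fujita}, from one valuation to two. As far as I understand, a minimization over valuations also replaces the cutting of centers in the recent proof of Fujita's freeness conjecture, \cite{OpenAI}; nothing from that paper is used here. The group theoretic induction in section 7.2 is in the spirit of \cite{Szegedy} and \cite{NPT}.

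\section{Preliminaries}

\subsection{Valuations}
By a valuation we mean a real valuation of the function field of $X$ which is trivial on $\C$. Its {\it center} $c(v)$ is the irreducible subvariety consisting of the points $x$ such that $v\geq 0$ on the algebraic local ring $\O_{X,x}$. At such a point the ideal of $c(v)$ is $\{v>0\}$. The center is all of $X$ only if $v$ is trivial. Valuations are evaluated on sections and on ideals by means of local generators at a point of the center.

We write $A(v)\in[0,\infty]$ for the log discrepancy. It is homogeneous of degree one, and $A(\ord_x)=n$. We use the following facts from \cite{JM}.

\medskip

(a) Let $\mu:X'\to X$ be a birational morphism with $X'$ smooth. Let $\zeta_1,\ldots,\zeta_n$ be algebraic local coordinates at a point $\eta\in X'$, in which the Jacobian of $\mu$ is a unit times $\prod\zeta_l^{A_l-1}$. If the center of $v$ on $X'$ contains $\eta$, then
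$$
A(v)\geq\sum A_l\,v(\zeta_l).
$$
For each $\alpha\in[0,\infty)^n$ the monomial valuation with $v(\zeta_l)=\alpha_l$ has $\eta$ in its center and gives equality.

\medskip

(b) $A$ is lower semicontinuous under pointwise convergence. If $x\in c(v)$ and $f\in\O_{X,x}$, then $v(f)\leq A(v)\,\ord_x(f)$. By Tychonoff's theorem, the set of valuations with $x\in c(v)$ and $A(v)\leq C$ is therefore compact.

\medskip

(c) Let $\mathfrak b_m$ be ideal sheaves, not all zero, with $\mathfrak b_m\mathfrak b_{m'}\subseteq\mathfrak b_{m+m'}$. Put $w(\mathfrak b_\bullet)=\inf_m w(\mathfrak b_m)/m$. Then the log canonical thresholds satisfy
$$
\sup_m\, m\,\lct(\mathfrak b_m)=\inf_w \frac{A(w)}{w(\mathfrak b_\bullet)},
$$
where $w$ runs over the nontrivial valuations with $A(w)<\infty$.

\medskip

From now on all valuations are assumed to have finite log discrepancy.

\subsection{The mean order of vanishing}
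Let $L$ be ample and put $N_m=h^0(X,mL)$, so that $N_m=m^nL^n/n!$ for $m\geq 1$. A basis $s_i$ of $H^0(X,mL)$ is {\it adapted} to $v$ if
$$
v\Big(\sum c_is_i\Big)=\min_{c_i\neq0}v(s_i)
$$
for all coefficients $c_i$. Since two flags in a vector space are split by a common basis, there is always a basis adapted to two given valuations. The number
$$
\frac{1}{mN_m}\sum_i v(s_i)
$$
is maximal when the basis is adapted to $v$, and we denote the maximum by $S_m(v)$.

By Blum and Jonsson, \cite{BJ}, $S_m(v)$ has a finite limit $S(v)$, which is positive if $v$ is nontrivial and depends only on the numerical class of $L$. The {\it stability threshold} of $L$ is
$$
\delta=\inf_{v\ {\rm nontrivial}} A(v)/S(v).
$$
It is positive, and by Theorem E of \cite{BJ} the infimum is attained. A nontrivial valuation with $A(v)=\delta S(v)$ will be called a {\it minimizer}. Translations of $X$ preserve $A$ and the numerical class of $L$, so translates of minimizers are minimizers.

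Put $d=(L^n)^{1/n}$. Vanishing to order $mt$ at a point imposes at most $(mt)^n/n!+O(m^{n-1})$ conditions on a section of $mL$. Hence
$$
S(\ord_0)\geq\int_0^d(1-t^n/d^n)\,dt=\frac{n}{n+1}\,d,
$$
and so
\be
\delta\leq (n+1)/d.
\ee

\subsection{Singular weights}
Give $L$ a metric whose curvature form $\omega\in c_1(L)$ is translation invariant, and let $dd^c=i\partial\bar\partial/2\pi$. If an ideal sheaf $\mathfrak a$ is generated by sections $s_i$ of $mL$, we write $\log|\mathfrak a|^2$ for $\log\sum|s_i|^2$. A {\it weight of degree $t$} is a finite sum
$$
\psi=\sum c_j\log|\mathfrak a_j|^2,\qquad c_j>0,\quad \sum c_jm_j=t,
$$
where $\mathfrak a_j$ is generated by sections of $m_jL$. It satisfies $t\omega+dd^c\psi\geq0$.

We put $v(\psi)=\sum c_jv(\mathfrak a_j)$. The threshold $\lct(\psi)$ is the supremum of all $c$ such that $e^{-c\psi}$ is integrable, and it equals $\inf A(v)/v(\psi)$. If $\lct(\psi)=1$, a log resolution shows that the multiplier ideal of $\psi$ is the ideal of a nonempty {\it reduced} algebraic set. See \cite{Lazarsfeld} for these facts and for Nadel's vanishing theorem.

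\section{Sums of valuations}

The form of the complex Brunn-Minkowski inequality that we need is Theorem 1.1 of \cite{B1}, with zero weight. For an open set $U$ in $\C^n$ and a point $x\in U$, let
$$
K_U(x)=\sup\Big\{|h(x)|^2;\ h\ {\rm holomorphic\ in}\ U,\ \int_U|h|^2\leq1\Big\}
$$
be the Bergman kernel on the diagonal.

\begin{thm}[Berndtsson] Let $D$ be a pseudoconvex domain in $\C^N_\tau\times\C^n_z$, with slices $D_\tau\subseteq\C^n$. Then $\log K_{D_\tau}(z)$ is plurisubharmonic on $D$, or identically $-\infty$.
\end{thm}

The pointwise sum of two valuations is in general not a valuation. The next theorem provides a substitute for it. The group structure of $X$ plays no role here.

\begin{thm} Let $v$ and $w$ be valuations whose centers both contain the point $x$. Then there is a valuation $u$ with $x\in c(u)$, such that
$$
A(u)\leq A(v)+A(w)
$$
and $u(f)\geq v(f)+w(f)$ for all $f\in\O_{X,x}$.
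\end{thm}

We first consider finitely many nonzero functions $f_1,\ldots,f_N$ in $\O_{X,x}$, all vanishing at $x$. For $y\in[0,\infty)^N$ put
$$
a(y)=\inf\{A(u);\ x\in c(u),\ u(f_i)\geq y_i\ {\rm for\ all}\ i\}.
$$
This function is homogeneous of degree one. It is finite, as we see by taking multiples of $\ord_x$.

\begin{lma} The function $a$ is convex.
\end{lma}

\begin{proof}
Let $\mu:X'\to X$ be a log resolution of $f_1\cdots f_N$ over a neighbourhood of $x$. At each point $\eta\in\mu^{-1}(x)$ there are algebraic local coordinates in which the functions $f_i\circ\mu$ and the Jacobian $J$ of $\mu$ are units times monomials. After rescaling the coordinates we have
\be
|f_i\circ\mu|^2\asymp\prod_l|\zeta_l|^{2b_{il}},\qquad |J|^2\asymp\prod_l|\zeta_l|^{2(A_l-1)}
\ee
on the unit polydisk. Note that $\sum_lb_{il}\geq1$, since $f_i(x)=0$. Finitely many of these polydisks cover $\mu^{-1}(x)$. Choose a coordinate ball $U$ around $x$, so small that they cover $\mu^{-1}(U)$ and that the $f_i$ are holomorphic and bounded on $U$.

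For $y\in\R^N$ let
$$
U_y=\{z\in U;\ |f_i(z)|^2<e^{-y_i}\ {\rm for\ all}\ i\}.
$$
These sets contain $x$, and they are the slices over ${\rm Re}\,\tau=y$ of the pseudoconvex domain in $\C^N\times U$ defined by $|f_i(z)e^{\tau_i/2}|<1$. A plurisubharmonic function of $\tau$ that depends only on ${\rm Re}\,\tau$ is convex. By Theorem 3.1,
$$
\kappa(y):=\log K_{U_y}(x)
$$
is therefore convex on $\R^N$. The lemma follows if we prove that
\be
\lim_{t\to\infty}\kappa(ty)/t=a(y)
\ee
for $y\in[0,\infty)^N$.

We start with the estimate from above. Let $u$ be a competitor in the definition of $a(y)$. Its center on $X'$ contains a point $\eta$ over $x$. Use the coordinates at $\eta$ and put $\alpha_l=u(\zeta_l)\geq0$. Then
$$
\sum_lb_{il}\alpha_l=u(f_i)\geq y_i,\qquad \sum_lA_l\alpha_l\leq A(u).
$$
By (3.1) there is an $\epsilon>0$, independent of $t\geq0$, such that $\mu$ maps the polydisk
$$
\Delta_t=\{|\zeta_l|^2<\epsilon e^{-t\alpha_l},\ l=1,\ldots,n\}
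$$
into $U_{ty}$. The map $\mu$ is injective outside a set of measure zero. If $h$ is holomorphic in $U_{ty}$, the submean value inequality thus gives
$$
\int_{U_{ty}}|h|^2\geq c\int_{\Delta_t}|h\circ\mu|^2\prod|\zeta_l|^{2(A_l-1)}
\geq c'\,|h(x)|^2e^{-t\sum A_l\alpha_l}.
$$
Hence $\kappa(ty)\leq tA(u)+C$, and the upper limit in (3.2) is at most $a(y)$.

For the estimate from below we take $h$ constant, which gives $\kappa(ty)\geq-\log{\rm Vol}(U_{ty})$. Let $\zeta$ be a point in one of our finitely many polydisks, off the coordinate hyperplanes, with $\mu(\zeta)\in U_{ty}$. Put $\alpha_l=-\log|\zeta_l|^2$. By (3.1) there is a constant $C\geq0$ such that $\sum_lb_{il}\alpha_l\geq ty_i-C$ for all $i$. The monomial valuation with weights $\alpha_l+C$ is then a competitor for $a(ty)$, so
$$
\sum A_l\alpha_l\geq t\,a(y)-C'.
$$
In polar coordinates the polydisk therefore contributes at most a constant times
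$$
\int_{\{\alpha\geq0,\ \sum A_l\alpha_l\geq ta(y)-C'\}}e^{-\sum A_l\alpha_l}\,d\alpha\leq C''(1+t)^ne^{-ta(y)}
$$
to the volume of $U_{ty}$. This proves (3.2).
\end{proof}

\noindent{\bf Proof of Theorem 3.2:} Being convex and homogeneous, $a$ is subadditive. Apply this to the vectors $(v(f_i))$ and $(w(f_i))$. For each $\epsilon>0$ we get a valuation $u$ with $x\in c(u)$ and
$$
A(u)\leq A(v)+A(w)+\epsilon,\qquad u(f_i)\geq v(f_i)+w(f_i).
$$
By (b) in section 2.1 the set of such $u$ is compact. As $\epsilon$ and the finite set of functions vary, these sets have the finite intersection property, so they have a common element. For units of $\O_{X,x}$ there is nothing to prove. \qed

\section{The center of a minimizer}

We now compare a minimizer with its translates.

\begin{thm} Let $L$ be an ample line bundle on an abelian variety $X$ of positive dimension. Then there is a minimizer whose center is an abelian subvariety $B\neq X$, possibly $B=\{0\}$.
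\end{thm}

\begin{proof}
Choose a minimizer $v$ whose center $B$ has the smallest possible dimension. Since $v$ is nontrivial, $B\neq X$. After a translation we may assume that $0\in B$.

Let $x\in B$, and let $w$ be the translate of $v$ with center $B-x$. It is a minimizer, and its center also contains the origin. Let $u$ be the valuation given by Theorem 3.2 at the origin. If $s_i$ is a basis of $H^0(X,mL)$ adapted to both $v$ and $w$, then
$$
S_m(u)\geq\frac1{mN_m}\sum u(s_i)\geq\frac1{mN_m}\sum\big(v(s_i)+w(s_i)\big)=S_m(v)+S_m(w).
$$
In the limit $S(u)\geq S(v)+S(w)>0$, so $u$ is nontrivial and
$$
A(u)\leq A(v)+A(w)=\delta\,\big(S(v)+S(w)\big)\leq\delta S(u).
$$
Thus $u$ is a minimizer.

On $\O_{X,0}$ we have $u\geq v$ and $u\geq w$, so $c(u)\subseteq B\cap(B-x)$. By the choice of $v$, the dimension of $c(u)$ is at least that of $B$. Since $B$ is irreducible it follows that $B-x=B$. This holds for all $x\in B$, so $B$ is a subgroup.
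\end{proof}

\section{Sections with large order of vanishing}

In this section we construct a weight that is singular along the minimizer and integrable away from its center. An average over an adapted basis would give a weight of degree about $\delta$. We shall see that degree about $n\delta/(n+1)$ is enough.

In the next two statements $L$ is assumed to be base point free. Given valuations $v$ and $w$ we can then choose $\sigma\in H^0(X,L)$ with $v(\sigma)=w(\sigma)=0$.

\begin{lma} Let $\alpha,\gamma,b\geq0$, and assume that
$$
\gamma w(s)-\alpha v(s)\geq-bm
$$
for all $m\geq1$ and all nonzero $s\in H^0(X,mL)$. Then
$$
\gamma S(w)-\alpha S(v)\geq-\frac{n}{n+1}\,b.
$$
\end{lma}

\begin{proof}
Write $\ell(s)=\gamma w(s)-\alpha v(s)$. Fix $m$, and let $s_i$ be a basis of $H^0(X,mL)$ adapted to both valuations. For $0\leq j\leq m$ the subspace $W_j=\sigma^{m-j}H^0(X,jL)$ has dimension $N_j$, where $N_0=1$, and $\ell\geq-bj$ on its nonzero elements.

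We claim that at least $N_j$ of the basis elements satisfy $\ell(s_i)\geq-bj$. If not, $W_j$ contains a nonzero section $s=\sum c_is_i$ which involves only basis elements with $\ell(s_i)<-bj$. Among these there is one with $v(s_i)=v(s)$, and it also satisfies $w(s_i)\geq w(s)$. Then $\ell(s)\leq\ell(s_i)<-bj$, which is a contradiction.

Arranging the numbers $\ell(s_i)$ in decreasing order we get
$$
\sum_i\ell(s_i)\geq-b\sum_{j=1}^mj(N_j-N_{j-1})=-b\Big(mN_m-\sum_{j<m}N_j\Big).
$$
Divide by $mN_m$. Since $\sum_{j<m}N_j/(mN_m)$ tends to $1/(n+1)$, the lemma follows.
\end{proof}

When $\gamma=0$ this is the inequality from \cite{Fujita} between the mean and the maximal order of vanishing. With two valuations it lets us make one order large while the other stays under control.

\begin{lma} Let $\lambda<\frac{n+1}{n}S(v)$ and $\lambda'>\frac{n+1}{n}S(w)$. Then for some $m$ there is a nonzero $s\in H^0(X,mL)$ with $v(s)>m\lambda$ and $w(s)<m\lambda'$.
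\end{lma}

\begin{proof}
Let $K\subseteq\R^2$ be the closure of the set of points $(v(s)/m,\,w(s)/m)$, where $m\geq1$ and $s$ is a nonzero section of $mL$. Taking products of powers of sections we see that $K$ is convex. The section $\sigma$ shows that $K$ contains the origin.

If the lemma is false, $K$ is disjoint from the open quadrant $\{(y,z);\ y>\lambda,\ z<\lambda'\}$. A separating line gives $\alpha,\gamma\geq0$, not both zero, such that
$$
\gamma z-\alpha y\geq\gamma\lambda'-\alpha\lambda=:-b
$$
on $K$. Evaluating at the origin we find $b\geq0$. By Lemma 5.1,
$$
\gamma S(w)-\alpha S(v)\geq\frac n{n+1}(\gamma\lambda'-\alpha\lambda).
$$
But by the choice of $\lambda$ and $\lambda'$ the right hand side is strictly larger than the left hand side.
\end{proof}

\begin{prop} Let $L$ be an ample line bundle on an abelian variety $X$ of dimension $n\geq1$, and let $t>n/(L^n)^{1/n}$. Then there are an abelian subvariety $B\neq X$ and a weight $\psi$ of degree smaller than $t$, whose multiplier ideal is the ideal of a nonempty reduced algebraic set $Z\subseteq B$.
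\end{prop}

\begin{proof}
The statement is unchanged if we replace $L$ by $3L$ and $t$ by $t/3$, so we may assume that $L$ is base point free. Let $v$ and $B$ be as in Theorem 4.1, normalized so that $A(v)=1$, and put
$$
\tau=\frac n{n+1}\,\delta.
$$
By (2.1), $\tau<t$. Moreover $\frac{n+1}nS(v)=1/\tau$, and $\frac{n+1}nS(w)\leq A(w)/\tau$ for every valuation $w$.

Fix a small $\epsilon>0$ and put $\lambda=(1-\epsilon)/\tau$. Let $\mathfrak b_m$ be the ideal sheaf generated by the sections $s$ of $mL$ with $v(s)\geq m\lambda$. Then $\mathfrak b_m\mathfrak b_{m'}\subseteq\mathfrak b_{m+m'}$. Lemma 5.2 shows that these ideals are not all zero, and that
$$
w(\mathfrak b_\bullet)\leq\frac{n+1}nS(w)\leq A(w)/\tau
$$
for every $w$. By (c) in section 2.1 there is an $m$ with $m\,\lct(\mathfrak b_m)>(1-\epsilon)\tau$. The weight
$$
\psi_0=\frac{(1-\epsilon)\tau}{m}\log|\mathfrak b_m|^2
$$
has degree $(1-\epsilon)\tau$. The function $e^{-\psi_0}$ is integrable, and $v(\psi_0)\geq(1-\epsilon)^2>1-2\epsilon$.

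Let $I_B$ be the ideal sheaf of $B$. It is generated by sections of $m_0L$ for some $m_0$, and $v(I_B)>0$. Neither of these numbers depends on $\epsilon$. Put
$$
\psi_1=\psi_0+\frac{2\epsilon}{v(I_B)}\log|I_B|^2.
$$
If $\epsilon$ is small enough, $\psi_1$ has degree smaller than $t$. Since $v(\psi_1)>1=A(v)$, the number $c=\lct(\psi_1)$ is smaller than 1.

Now take $\psi=c\psi_1$. Then $\lct(\psi)=1$, so the multiplier ideal of $\psi$ defines a nonempty reduced set $Z$. Outside $B$ the difference $\psi_1-\psi_0$ is locally bounded, so $e^{-\psi}$ is locally integrable there. Hence $Z\subseteq B$.
\end{proof}

\section{The Ito-Lozovanu conjecture}

\noindent{\bf Proof of Theorem 1.1:} We use induction on $n$, the case $n=0$ being trivial. Put $g=|\Gamma|$ and let $\pi:X\to X'=X/\Gamma$ be the quotient map. The tensor product of the translates of $M$ under $\Gamma$ descends to an ample line bundle $L$ on $X'$. Then $\pi^*L$ is numerically equivalent to $gM$, so $L^n=g^{n-1}M^n$. Condition (1.1) for $B=X$ says precisely that
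$$
n/(L^n)^{1/n}<1/g.
$$

Apply Proposition 5.3 on $X'$. We get a function $\psi$ with $t\omega+dd^c\psi\geq0$ for some $t<1/g$, whose multiplier ideal defines a nonempty reduced set $Z$ contained in an abelian subvariety $B'\neq X'$. Translating by a point of $Z$, which preserves $\omega$ and $B'$, we may assume that $0\in Z$.

Let $B$ be the identity component of $\pi^{-1}(B')$ and put $Y=\pi^{-1}(Z)$. Then
$$
\Gamma\subseteq Y\subseteq B+\Gamma.
$$
Since $\pi$ is a local biholomorphism, the multiplier ideal of $\psi\circ\pi$ is the ideal $I_Y$ of the reduced set $Y$. The bundle $M$ has a smooth metric with curvature $\pi^*\omega/g$. Multiplying it by $e^{-\psi\circ\pi}$ we get a singular metric with curvature at least $(1/g-t)\pi^*\omega$. As $K_X$ is trivial, Nadel's theorem gives $H^1(X,M\otimes I_Y)=0$. Hence every section of $M$ over $Y$ extends to $X$.

Now prescribe values on $\Gamma$. A connected component $B+\gamma$ of $B+\Gamma$ meets $\Gamma$ in $\gamma+(\Gamma\cap B)$. If we identify this component with $B$, the restriction of $M$ to it is numerically equivalent to $M|_B$, so it satisfies (1.1) for the group $\Gamma\cap B$. By the induction hypothesis the prescribed values are attained by a section over $B+\Gamma$. We restrict this section to $Y$ and then extend it to $X$. \qed

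\bigskip

Notice that the degree of $\psi$ is not subtracted from $M$ when we pass to $B$. This is why no loss accumulates in the induction.

\bigskip

\noindent{\bf Proof of Theorem 1.2:} Let $a/b$ be larger than the right hand side of (1.2), and let $M$ be numerically equivalent to $abL$. An abelian subvariety $B$ of dimension $k$ contains $b^{2k}$ points of $X[b]$, and
$$
M^k\cdot B=b^{2k}(a/b)^k\,L^k\cdot B>k^kb^{2k}.
$$
By Theorem 1.1, $M$ separates $X[b]$. This proves (1.2).

The maximum in (1.2) is attained, since the degrees are positive integers. If $L^k\cdot B>((p+2)k)^k$ for all $B$, we therefore get $\beta(L)<1/(p+2)$, and $N_p$ follows from the theorem of Caucci quoted in the introduction. The statement about base points is Theorem 1.1 for $\Gamma=\{0\}$, applied to all translates of $L$. \qed

\section{Coverings of abelian groups}

Write $\Phi(k)=k^k/k!$. Given subgroups $H_1,\ldots,H_k$ and a set of indices $I$, we put $H_I=\bigcap_{i\in I}H_i$.

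\subsection{Cyclic quotients}
We first translate a covering into a base point.

\begin{prop} Let the cosets $x_i+H_i$, $i=1,\ldots,k$, cover a finite abelian group $G$, and assume that all the groups $G/H_i$ are cyclic. Then there is a nonempty set $I$ of indices with $[G:H_I]\leq\Phi(|I|)$.
\end{prop}

\begin{proof}
Choose pairwise non-isogenous elliptic curves $E_i=\C/\Lambda_i$, and homomorphisms $\varphi_i:G\to E_i$ with kernel $H_i$. Let
$$
P=E_1\times\ldots\times E_k=\C^k/\Lambda,\qquad\varphi=(\varphi_1,\ldots,\varphi_k).
$$
The divisor
$$
\Theta=\sum_i\{z\in P;\ z_i=\varphi_i(x_i)\}
$$
defines the product principal polarization. Since the cosets cover $G$, the group $\varphi(G)$ is contained in $\Theta$.

Let $\langle\cdot,\cdot\rangle$ be the Riemann form of $\Theta$, an alternating form which is unimodular on each $\Lambda_i$. Let $\Lambda^+\supseteq\Lambda$ be the preimage of $\varphi(G)$ in $\C^k$, and let
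$$
\Lambda^-=\{\lambda;\ \langle\lambda,\Lambda^+\rangle\subseteq\Z\}\subseteq\Lambda
$$
be its dual lattice. Put $X=\C^k/\Lambda^-$, let $\pi:X\to P$ be the natural isogeny, and let $L=\pi^*\O(\Theta)$.

For $p\in P$ the flat bundle $\O(\Theta-p)\otimes\O(\Theta)^{-1}$, where $\Theta-p$ is the translated divisor, is given by the character $\exp(\pm2\pi i\langle p,\cdot\rangle)$ of $\Lambda$. It becomes trivial on $X$ exactly when $p\in\varphi(G)$. Hence $\pi_*\O_X$ is the direct sum of these bundles for $p\in\varphi(G)$, and
$$
H^0(X,L)=\bigoplus_{p\in\varphi(G)}\pi^*H^0(P,\O(\Theta-p)).
$$
Each summand is spanned by one section, with divisor $\pi^*(\Theta-p)$. All these divisors pass through the origin, so the origin is a base point of $L$.

Since the curves $E_i$ are pairwise non-isogenous, the abelian subvarieties of $X$ are the images $B_I$ of the coordinate subspaces $\C^I$. The lattice $\Lambda^-\cap\C^I$ is dual to the projection of $\Lambda^+$ to $\C^I$. Its index in $\bigoplus_{i\in I}\Lambda_i$ is therefore the order of the image of $G$ in $\prod_{i\in I}E_i$, which is $[G:H_I]$. Thus
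\be
L^{|I|}\cdot B_I=|I|!\,[G:H_I].
\ee
By Theorem 1.1 this number is at most $|I|^{|I|}$ for some nonempty $I$.
\end{proof}

\begin{preremark} For $k\geq 2$ the group $\F_2^{k-1}$ is covered irredundantly by the hyperplanes $y_i=1$ and $\sum y_i=0$. So the index in Theorem 1.3 can be $2^{k-1}$. The corresponding bundle $L$ has a base point, which by \cite{JP} means that $\beta(L)=1$. By (7.1) it has $h^0(X,L)=2^{k-1}$, and $h^0(B,L)=2^{\dim B}$ for $B\neq X$. Letting $k$ tend to infinity we see that the constant in (1.3) is at least 2. I do not know its best value. The four lines through the origin in $\F_3^2$ give index 9, to be compared with $\Phi(4)=32/3$.
\end{preremark}

\subsection{The general case}
We have $\Phi(1)=1$, and the ratios $\Phi(j+1)/\Phi(j)=(1+1/j)^j$ increase with $j$. It follows that $\Phi$ is increasing and that
\be
\Phi(a+1)\Phi(b)\leq\Phi(a+b)
\ee
for $a\geq0$ and $b\geq1$.

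\bigskip

\noindent{\bf Proof of Theorem 1.3:} By \cite{Neumann} all the $H_i$ have finite index. Dividing by their intersection we may assume that $G$ is finite. We use induction on $k$ and, for fixed $k$, on $\sum[G:H_i]$. The case $k=1$ is trivial.

We first show that it is enough to find a nonempty proper subset $I$ of $\{1,\ldots,k\}$ such that
\be
[G:H_I]\leq\Phi(|I|+1).
\ee
Take a maximal such $I$. Since the covering is irredundant, some point $x$ lies in none of the cosets with index in $I$. The whole coset $x+H_I$ is then disjoint from them, so it is covered by the remaining cosets. Choose a minimal set $J$ of indices, disjoint from $I$, whose cosets cover $x+H_I$. After a translation this gives an irredundant covering of $H_I$ by cosets of the groups $H_I\cap H_j$, $j\in J$. As $1\leq|J|<k$, the induction hypothesis and (7.2) give
$$
[G:H_{I\cup J}]\leq\Phi(|I|+1)\Phi(|J|)\leq\Phi(|I\cup J|).
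$$
By the maximality of $I$, the set $I\cup J$ consists of all the indices. This is the desired bound.

Suppose now that all the groups $G/H_i$ are cyclic. The set $I$ from Proposition 7.1 either consists of all the indices or satisfies (7.3), and in both cases we are done.

Otherwise we may assume that $G/H_k$ is not cyclic. Then there is a subgroup $H'$ strictly between $H_k$ and $G$. Replace $x_k+H_k$ by $x_k+H'$ and pass to an irredundant subcovering. It contains $x_k+H'$, since the first $k-1$ cosets do not cover $G$. Its other members are indexed by a set $I\subseteq\{1,\ldots,k-1\}$, which is nonempty since $H'\neq G$. The new covering has either fewer than $k$ members, or $k$ members and a smaller sum of indices. By induction
$$
[G:H_I]\leq[G:H_I\cap H']\leq\Phi(|I|+1),
$$
so (7.3) holds. \qed

\subsection{Nowhere zero vectors}
Corollary 1.4 is the case $r=2$ of the following statement, with $T_1$ the identity and $b_1=b_2=0$, since $e^2<8$.

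\begin{thm} Let $T_1,\ldots,T_r$ be invertible $N\times N$ matrices over $\F_q$, where $q>e^r$, and let $b_1,\ldots,b_r\in\F_q^N$. Then there is an $x\in\F_q^N$ such that none of the vectors $T_jx-b_j$ has a zero coordinate.
\end{thm}

\begin{proof}
If not, the $rN$ affine hyperplanes on which these coordinates vanish cover $\F_q^N$. Choose an irredundant subcovering, with $k$ members. At least $k/r$ of them come from the rows of one matrix, and these rows are linearly independent. The intersection of the corresponding $k$ linear hyperplanes therefore has index at least $q^{k/r}>e^k$. This contradicts Theorem 1.3.
\end{proof}

\end{document}
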